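# Very weak solutions of quadratic Hessian equations beyond the exponent 1/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the real and the complex 2-Hessian equation, in every dimension, we show that very weak solutions of class $C^{1,\alpha_0}$ are dense in $C^0$ for some $\alpha_0>1/3$. The known range for the complex equation in $\mathbb C^n$ was $\alpha<1/(2n+1)$. The result is new even for the Monge–Ampère equation in the plane, where the known range was $\alpha<1/3$. For each $\alpha\le\alpha_0$ we also determine exactly which right-hand sides admit a $C^{1,\alpha}$ solution.

## 1. Introduction

### The equations

Write $\xi^{\otimes2}=\xi\otimes\xi$ and $\xi\odot\eta=\frac12(\xi\otimes\eta+\eta\otimes\xi)$, and abbreviate $(\nabla u)^{\otimes 2}$ to $\nabla u^{\otimes2}$. Let $Q$ be a nonzero quadratic form on the space $\mathrm{Sym}_d$ of real symmetric $d\times d$ matrices such that
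$$Q(\xi^{\otimes2})=0\qquad\text{for all }\xi\in\mathbb R^d.\tag{1.1}$$
We write $Q(\cdot,\cdot)$ for the associated symmetric bilinear form. There are two main examples, both with $n\ge2$.

* **Real case:** $d=n$ and $Q(D^2u)=\sigma_2(D^2u)$.
* **Complex case:** $\mathbb R^d=\mathbb C^n$ and $Q(D^2u)=\sigma_2\big((u_{z_j\bar z_k})_{j,k}\big)$.

For $n=2$ these are the real and complex Monge–Ampère operators. For a symmetric matrix field $X$ put
$$LX=\sum_{i,j}\partial_i\partial_j\,Q(e_i\odot e_j,X).$$
Smooth functions satisfy $Q(D^2u)=-L(\nabla u^{\otimes2})$; see §2. A real function $u\in W^{1,2}_{\rm loc}$ is a *very weak solution* of
$$Q(D^2u)=f\tag{1.2}$$
if $-L(\nabla u^{\otimes2})=f$ as distributions. In the two examples this is the notion used in [Iw, LP, LQ, DM]. In the complex case it reads
$$\langle f,\varphi\rangle=-\frac12\sum_{j,k}\int\big(\varphi_{z_j\bar z_j}u_{z_k}u_{\bar z_k}-\varphi_{z_j\bar z_k}u_{z_k}u_{\bar z_j}\big),\qquad\varphi\in C_c^\infty .$$

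### Previous results

Density of $C^{1,\alpha}$ very weak solutions in $C^0$ was known in the following ranges.

| Equation | Range | Authors |
|---|---|---|
| real, $n=2$ | $\alpha<1/7$ | Lewicka–Pakzad [LP] |
| real, $n=2$ | $\alpha<1/5$ | Cao–Székelyhidi [CS] |
| real, $n=2$, $f\in L^{3/2}$ | $\alpha<1/3$ | Cao–Hirsch–Inauen [CHI1] |
| real | $\alpha<1/(1+n+n^2)$ | Li–Qiu [LQ] |
| real, $f\in L^p$, $p>(2n+1)/4$ | $\alpha<1/(2n+1)$ | Dinew–Myga [DM] |
| complex, $f\in L^p$, $p>n+\frac12$ | $\alpha<1/(2n+1)$ | Dinew–Myga [DM] |

Inauen [In] reached $\alpha<1/(2n-1)$ for isometric immersions of codimension one. He remarks that his method also applies in the Monge–Ampère setting, which would give that range for the real equation. The recent account [IL] lists $1/3$ as the best known threshold in the plane. By analogy with Onsager's conjecture, $1/3$ has been a candidate for the true threshold in these problems; see the discussion in [In]. In the plane there are rigidity theorems for $\alpha>2/3$ [LP].

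### New results

Throughout, $C^{k,\alpha}(\mathbb R^d)$ is the space of functions with finite global norm, and $C^{k,\alpha}(\overline\Omega)$ is the space of their restrictions.

In Theorems 1 and 2, $Q$ is the real or the complex 2-Hessian, and $\Omega\subset\mathbb R^d$ is any nonempty bounded open set.

**Theorem 1.** *There is $\alpha_0\in(\frac13,\frac12)$, depending only on $Q$, with the following property. If $f\in L^p(\Omega)$, $p>d/2$, and*
$$\alpha=\min\Big\{\alpha_0,\ 1-\frac d{2p}\Big\},$$
*then the very weak solutions of (1.2) in $C^{1,\alpha}(\overline\Omega)$ are dense in $C^0(\overline\Omega)$.*

*When $1-\frac d{2p}\le\alpha_0$, this exponent is optimal: for any $\alpha'>\alpha$, some $f\in L^p(\Omega)$ admits no solution in $C^{1,\alpha'}(\overline\Omega)$.*

In $\mathbb C^n$ the exponent is $\min\{\alpha_0,1-n/p\}$. It exceeds $1/(2n+1)$ for every $p>n+\frac12$, and it exceeds $1/3$ for every $p>3n/2$. For the real Monge–Ampère equation in the plane it exceeds $1/3$ for every $p>3/2$. Thus $1/3$ is not the threshold for density of very weak solutions, in any dimension.

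**Theorem 2.** *Let $0<\alpha\le\alpha_0$ and let $f$ be a distribution on $\Omega$. The following are equivalent.*

1. *Equation (1.2) has a very weak solution in $C^{1,\alpha}(\overline\Omega)$.*
2. *$f=\Delta\psi$ in $\Omega$ for some $\psi\in C^{0,2\alpha}(\overline\Omega)$.*
3. *The very weak solutions in $C^{1,\alpha}(\overline\Omega)$ are dense in $C^0(\overline\Omega)$.*

Both theorems come from a statement on the whole space, valid for every $Q$.

**Theorem 3.** *Let $Q\ne0$ satisfy (1.1). There is $\alpha_0=\alpha_0(Q)\in(\frac13,\frac12)$ such that the following holds. Let $0<\alpha\le\alpha_0$, $F\in C^{0,2\alpha}(\mathbb R^d;\mathrm{Sym}_d)$ and $\varepsilon>0$, and let $\underline u$ be bounded and uniformly continuous. Then there is $u\in C^{1,\alpha}(\mathbb R^d)$ with*
$$L(\nabla u^{\otimes2})=LF,\qquad \sup|u-\underline u|<\varepsilon .$$

The gain $\alpha_0-\frac13$ given by the proof is very small. We do not determine the optimal exponent for smooth $f$.

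### The idea

The following description is informal and is not used in the proofs.

A Nash–Kuiper corrugation $\sqrt{2\rho}\,\lambda^{-1}\sin\lambda x_1$ removes a defect $\rho\, e_1^{\otimes2}$. It creates curvature of size $\lambda\sqrt\rho$ in the direction $e_1$. It also creates a defect of size $|s|\sqrt\rho/\lambda$ in the direction $e_2$, where $s=\partial_{22}u$. So the product of the defect and the transversal curvature, which we call the *flux*, is reproduced up to a constant, whatever $\lambda$ is. For a defect $\delta$ and a Hessian $\delta^{1/2}\lambda$, constant flux means $\delta^{1/2}\sim\lambda^{-1/3}$. This is the origin of the exponent $1/3$.

We construct a step that multiplies the flux by a small constant. First we add an oscillation whose profile solves
$$G''=-1+\kappa/G,\qquad\kappa\ll1 .$$
Its graph consists of almost parabolic arcs joined by sharp ridges. Over the arcs the surface is nearly ruled, and a corrugation along the rulings produces almost no flux. On the ridges the remaining defect is so small that the flux is $O(\kappa)$. All other steps multiply the flux by constants independent of $\kappa$. We then iterate with a *fixed* ratio of scales, so that a constant gain per stage becomes a gain in the Hölder exponent.

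The corrugation in Lemma 4 is the standard one from [LP, CS]. Lemma 5 uses Källén's iteration [Ka] and a variant of the iterated integration by parts in [CHI2]. The two-scale pattern of §4 resembles the herringbone patterns of thin films [KN]. The reduction of the flux is the new ingredient.

## 2. Preliminaries

### Algebra

Put $m(\xi,\eta)=Q(\xi^{\otimes2},\eta^{\otimes2})$. Expanding $Q((\xi+t\eta)^{\otimes2})=0$ in $t$ gives
$$Q(\xi^{\otimes2},\xi\odot\eta)=0,\qquad 2Q(\xi\odot\eta)=-m(\xi,\eta).\tag{2.1}$$
Hence $Q((\xi+\eta)^{\otimes2},\xi\odot\eta)=-m(\xi,\eta)$. This is the identity $Q(D^2u,D^2v)=-L(\nabla u\odot\nabla v)$ at the level of symbols. The first identity in (2.1) says that $L(\operatorname{sym}\nabla V)=0$ for every vector field $V$.

The matrices $\xi^{\otimes2}$ span $\mathrm{Sym}_d$, so $m$ does not vanish identically. Also $m(\xi,\eta+t\xi)=m(\xi,\eta)$, so $m$ is nonzero on some orthonormal pair. In proving Theorem 3 we may rotate coordinates and multiply $Q$ by a nonzero constant. In §§2–6 we therefore assume $m(e_1,e_2)=1$. Then
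$$m(e_1,te_1+e_2)=1,\qquad m(e_2,te_1+e_2)=t^2.\tag{2.2}$$

Write $X\equiv Y$ if $L(X-Y)=0$. Constant matrices and symmetric gradients are $\equiv0$. Since $\nabla u\odot\nabla w=\operatorname{sym}\nabla(w\nabla u)-wD^2u$, we have
$$\nabla(u+w)^{\otimes2}\equiv\nabla u^{\otimes2}-2wD^2u+\nabla w^{\otimes2}.\tag{2.3}$$

For $e\in\mathbb R^d$ let $P_e=\sum_{i,j} Q(e_i\odot e_j,e^{\otimes2})\partial_i\partial_j$. Thus $L(re^{\otimes2})=P_er$ for scalar functions $r$. We let $P_e$ act on matrix fields entry by entry. It commutes with $L$, so for every matrix field $Z$,
$$P_eZ\equiv(LZ)\,e^{\otimes2}.\tag{2.4}$$

### Estimates

The supremum norm on $\mathbb R^d$ is denoted by $\|\cdot\|$. We write $X=O_\nu(a)$ if
$$\|\nabla^lX\|\le C_l\,a\,\nu^l\qquad\text{for all }l\ge0 .$$
The constants never depend on the parameters $\omega,\tau,\lambda,\mu,\Lambda$ used below. In Lemmas 4 and 5, the constants in the conclusion depend only on $Q$ and on the constants in the hypotheses.

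We use the following consequences of the product and chain rules without comment.

* An $O_\nu(a)$ field is $O_{\nu'}(a)$ for $\nu'\ge\nu$, and $O_\nu(a)O_\nu(a')=O_\nu(aa')$.
* Let $X,X'=O_\nu(1)$ take values in a fixed compact convex set, near which $\Psi$ is smooth. Then $\Psi(X)=O_\nu(1)$. If $X-X'=O_\nu(a)$, then $\Psi(X)-\Psi(X')=O_\nu(a)$.

### Fourier cut-offs

Let $B_\nu$ be the closed ball of radius $\nu$ about $0$. The *spectrum* of a bounded field is the support of its Fourier transform. Fix a real, even, smooth function $\zeta$ supported in $B_1$ and equal to $1$ near $B_{1/2}$. Let $S_\nu$ be the Fourier multiplier $\zeta(\cdot/\nu)$.

The operators $S_\nu$ are uniformly bounded on $L^\infty$ and preserve $\equiv$. They fix fields with spectrum in $B_{\nu/2}$. By Bernstein's inequality, a bounded field $X$ with spectrum in $B_\nu$ is $O_\nu(\|X\|)$. All moments of positive order of the kernel of $S_\nu$ vanish, so Taylor's formula gives
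$$\|X-S_\nu X\|\le C_N\nu^{-N}\|\nabla^NX\|,\qquad \|X-S_\nu X\|\le C_N\nu^{-N-\beta}[\nabla^NX]_{C^{0,\beta}}\tag{2.5}$$
for integers $N\ge0$ and $0<\beta<1$.

### Rescaling

The *$(\delta,\Lambda)$-rescaling* replaces an unknown $u$ by $\delta^{-1/2}\Lambda\,u(\cdot/\Lambda)$. It replaces a matrix field or a defect coefficient $X$ by $\delta^{-1}X(\cdot/\Lambda)$.

This preserves relations of the form $\nabla u^{\otimes2}+X\equiv Y$. It divides frequencies by $\Lambda$ and Hessians by $\delta^{1/2}\Lambda$. When rescalings are composed, their parameters multiply.

## 3. Two perturbation lemmas

The first lemma computes the leading error of a corrugation exactly.

**Lemma 4.** *Let $D^2u,\ b,\ \nabla\phi=O_1(1)$. Let $e\in\{e_1,e_2\}$ satisfy $m(e,\nabla\phi)\ge\frac12$, and let $\lambda\ge1$. Put $w=\sqrt2\,\lambda^{-1}b\sin\lambda\phi$ and*
$$r=\frac{2\sqrt2\,b\,Q(D^2u,\nabla\phi^{\otimes2})\sin\lambda\phi+\frac12b^2\,Q(D^2\phi,\nabla\phi^{\otimes2})\sin2\lambda\phi}{m(e,\nabla\phi)} .$$
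*Then $r=O_\lambda(1)$ and*
$$\nabla u^{\otimes2}+b^2\nabla\phi^{\otimes2}\equiv\nabla(u+w)^{\otimes2}+\lambda^{-1}r\,e^{\otimes2}+O_\lambda(\lambda^{-2}),\tag{3.1}$$
$$D^2(u+w)=-\sqrt2\,\lambda b\sin(\lambda\phi)\,\nabla\phi^{\otimes2}+O_\lambda(1).\tag{3.2}$$

*Proof.* The bound on $r$ and formula (3.2) follow by differentiation. We also have
$$\nabla w^{\otimes2}=b^2(1+\cos2\lambda\phi)\nabla\phi^{\otimes2}+2\lambda^{-1}b\sin(2\lambda\phi)\,\nabla b\odot\nabla\phi+O_\lambda(\lambda^{-2}).$$
Subtract the symmetric gradient of $(2\lambda)^{-1}b^2\sin(2\lambda\phi)\nabla\phi$ and use (2.3). This gives
$$\nabla u^{\otimes2}+b^2\nabla\phi^{\otimes2}\equiv\nabla(u+w)^{\otimes2}+\lambda^{-1}\big(X_1\sin\lambda\phi+X_2\sin2\lambda\phi\big)+O_\lambda(\lambda^{-2}),$$
where
$$X_1=2\sqrt2\,bD^2u,\qquad X_2=\tfrac12b^2D^2\phi-b\,\nabla b\odot\nabla\phi .$$

For $j=1,2$ let $Z_j=-(j\lambda)^{-2}m(e,\nabla\phi)^{-1}X_j\sin j\lambda\phi$. Since $X_j=O_1(1)$,
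$$P_eZ_j=X_j\sin j\lambda\phi+O_\lambda(\lambda^{-1}),\qquad LZ_j=\frac{Q(X_j,\nabla\phi^{\otimes2})}{m(e,\nabla\phi)}\sin j\lambda\phi+O_\lambda(\lambda^{-1}).$$
Now (3.1) follows from (2.4), because $Q(\nabla b\odot\nabla\phi,\nabla\phi^{\otimes2})=0$ by (2.1). ∎

The second lemma turns a small, slowly varying error into a multiple of $e_1^{\otimes2}$, with very little change in the Hessian.

**Lemma 5.** *Let $D^2v=O_\omega(1)$ and $E=O_\omega(\omega^2)$. If $\omega>0$ is small enough, depending on $Q$ and the constants in these bounds, there are real functions $w,r=O_1(\omega)$ with*
$$\nabla v^{\otimes2}+E\equiv\nabla(v+w)^{\otimes2}+r\,e_1^{\otimes2}+O_1(\omega^{20}).$$

*Proof.* Let $J=d(d+1)/2$. Fix $\xi_1,\dots,\xi_J\in\mathbb R^d$ such that the $\xi_j^{\otimes2}$ form a basis of $\mathrm{Sym}_d$ and
$$m(e_1,\xi_j)\ne0,\qquad m(e_1,\xi_i\pm\xi_j)\ne0\quad(i\ne j).$$
This is possible because each condition is the nonvanishing of a nonzero polynomial. Let $\ell_1,\dots,\ell_J$ be the dual basis. Fix $M$, independent of $\omega$, with $M\ge2+\|\ell_j(\omega^{-2}E)\|$ for all $j$.

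Define $a_j^{(0)}=\sqrt M$ and, for $0\le k\le8$,
$$a_j^{(k+1)}=\Big[M+\ell_j\Big(\omega^{-2}E-\sum_i(\nabla a_i^{(k)})^{\otimes2}\Big)\Big]^{1/2}.$$
By induction $a_j^{(k)}=O_\omega(1)$. Hence the inner sum is $O_\omega(\omega^2)$, and the radicands are at least $1$ for small $\omega$. A second induction gives
$$a_j^{(k+1)}-a_j^{(k)}=O_\omega(\omega^{2k}),\qquad(\nabla a_j^{(k+1)})^{\otimes2}-(\nabla a_j^{(k)})^{\otimes2}=O_\omega(\omega^{2k+2}).$$
Therefore $a_j=a_j^{(9)}$ satisfies
$$\sum_j\big(a_j^2\xi_j^{\otimes2}+\nabla a_j^{\otimes2}\big)=M\sum_j\xi_j^{\otimes2}+\omega^{-2}E+O_\omega(\omega^{18}).\tag{3.3}$$

Put $w=\sqrt2\,\omega\sum_ja_j\sin(\xi_j\cdot x)$. The non-oscillating part of $\nabla w^{\otimes2}$ is $\omega^2$ times the left side of (3.3). Constant matrices are $\equiv0$, so (2.3) gives
$$\nabla v^{\otimes2}+E\equiv\nabla(v+w)^{\otimes2}+\sum_\xi X_\xi\,\mathrm e^{\mathrm i\xi\cdot x}+O_1(\omega^{20}),\qquad X_\xi=O_\omega(\omega).$$
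Here $\xi$ runs over $\pm\xi_j$, $\pm2\xi_j$ and $\pm\xi_i\pm\xi_j$ with $i\neq j$. In every case $m(e_1,\xi)\ne0$.

Consider a term $Y=X\mathrm e^{\mathrm i\xi\cdot x}$ with such a $\xi$ and with $X=O_\omega(a)$. Then
$$P_{e_1}Y=\big(-m(e_1,\xi)X+O_\omega(\omega a)\big)\mathrm e^{\mathrm i\xi\cdot x}.$$
By (2.4),
$$Y\equiv-\frac{LY}{m(e_1,\xi)}\,e_1^{\otimes2}+X'\mathrm e^{\mathrm i\xi\cdot x},\qquad LY=O_1(a),\quad X'=O_\omega(\omega a).$$
Apply this nineteen times to each term of the sum, and take real parts. ∎

## 4. A profile with small flux

Fix $\kappa=10^{-3}$. We write $\langle\cdot\rangle$ for the mean of a periodic function of $t$. In this section a prime denotes $\partial_t$.

**Lemma 6.** *There are $T>0$, $G_0\in(0,\kappa)$ and a smooth function $q$ with $q(t+T)=-q(t)$, such that $G=G_0+q^2$ satisfies*
$$G\le1,\qquad GG''+q^2=\kappa-G_0,\qquad G_0|q'|\le\kappa,\qquad \tfrac12\le\langle q^2\rangle\le1,\qquad\langle G'^2\rangle\le1 .$$

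*Proof.* The potential $V(y)=y-\kappa\log y$ is strictly convex on $(0,\infty)$. It has its minimum at $\kappa$ and tends to infinity at both ends. Let $G$ solve
$$G''=-V'(G)=-1+\kappa/G,\qquad G(0)=1,\quad G'(0)=0.$$
Then $\frac12G'^2+V(G)=1$. So $G$ is periodic, with least period $T$ say. It oscillates between $1$ and the number $G_0\in(0,\kappa)$ with $V(G_0)=1$.

The minimum is attained once per period, and $G''>0$ there. Hence $G-G_0$ has a smooth square root $q$ that changes sign at each zero. It satisfies $q(t+T)=-q(t)$. The differential equation gives $GG''=\kappa-G_0-q^2$.

By convexity of $V$,
$$2q^2q'^2=\tfrac12G'^2=V(G_0)-V(G)\le-V'(G_0)\,q^2\le\kappa q^2/G_0 .$$
Thus $G_0|q'|\le\sqrt{\kappa G_0/2}\le\kappa$.

Averaging the differential equation gives $\langle1/G\rangle=1/\kappa$. By Jensen's inequality, $\langle\log G\rangle\ge\log\kappa$. Averaging $GG''=\kappa-G$ gives $\langle G'^2\rangle=\langle G\rangle-\kappa\le1$. Finally, averaging the energy identity gives
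$$\tfrac32\langle G\rangle=1+\tfrac\kappa2+\kappa\langle\log G\rangle>0.99 .$$
So $\langle q^2\rangle=\langle G\rangle-G_0>\frac12$. ∎

Fix the absolute constants
$$K=2\kappa^{-1}\big(1+\sup|G''|+\sup|q'|\big)\ge2000,\qquad c=K^{-3/2}.$$
For parameters $\rho>0$, $s\in\mathbb R$ and $\gamma>0$, define the numbers
$$\chi=\frac{\rho s}{\sqrt{\rho^2s^2+\kappa^2}},\qquad\Theta=\langle q^2\rangle+\tfrac12\chi^2\langle G'^2\rangle\in[\tfrac12,\tfrac32],$$
and the functions of $t$
$$g=\frac{\chi\gamma}{\sqrt2}\,G,\qquad b=\sqrt{c+2sg},\qquad h(t)=\int_0^t\frac{\gamma q}{b}.\tag{4.1}$$
Since $sg\ge0$, we have $b\ge\sqrt c$. So $g,b,1/b,h$ are smooth in $(\rho,s,\gamma,t)$.

The functions $g$ and $b$ are $T$-periodic, while $h'$ changes sign under $t\mapsto t+T$. Hence $h$ is $2T$-periodic, and
$$\langle b^2h'\rangle=0,\qquad\langle g'^2+b^2h'^2\rangle=\Theta\gamma^2,\qquad b^2-2sg=c.\tag{4.2}$$

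**Lemma 7.** *If $K^{-1}\le\rho\le K$, $|\rho s|\le1$ and $\gamma^2\le2\rho$, then*
$$K^{-3/4}\le b\le2K^{1/4},\qquad\big|b^2(sh'^2+g'')\big|\le4\kappa,\qquad|b^3h''|\le4\kappa .$$

*Proof.* The hypotheses give $|s|\gamma^2\le2|\rho s|\le2$ and $c\gamma\le\sqrt2/K$. The first claim follows from
$$c\le b^2\le1+2|s|\sqrt\rho\le1+2\sqrt K .$$

By Lemma 6,
$$b^2(sh'^2+g'')=s\gamma^2(q^2+\chi^2GG'')+cg''=s\gamma^2(1-\chi^2)q^2+s\gamma^2\chi^2(\kappa-G_0)+cg''.$$
The first term has modulus at most $2|\rho s|\kappa^2/(\rho^2s^2+\kappa^2)\le\kappa$. The second has modulus at most $2\kappa$. The third has modulus at most $\sup|G''|/K\le\kappa$.

For the last claim, write $b^2=c+A(G_0+q^2)$ with $A=\sqrt2\,s\chi\gamma$. Then
$$b^3h''=\gamma\big(b^2q'-\tfrac12(b^2)'q\big)=\gamma(c+AG_0)q'.$$
Its modulus is at most $\sqrt2\sup|q'|/K+2\sqrt2\,\kappa\le4\kappa$. ∎

## 5. One stage

Let $0<\omega\le\frac12$ and $\tau=\omega^4$. Let $\{i,j\}=\{1,2\}$. A triple $(u,\rho,E)$, consisting of two bounded real functions and a bounded symmetric matrix field, is *normalized of type $i$* if:

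* **(N1)** $u,\rho,E$ have spectrum in $B_\tau$;
* **(N2)** $K^{-1}\le\rho\le K$ and $|\rho\,\partial_{jj}u|\le1$;
* **(N3)** $\|D^2u-(\partial_{jj}u)\,e_j^{\otimes2}\|\le\tau$ and $\|E\|\le\tau$.

Its *content* is the matrix field $\nabla u^{\otimes2}+\rho\,e_i^{\otimes2}+E$.

**Proposition 8.** *There is $\omega=\omega(Q)\in(0,\frac12]$ with the following property. Let $\Lambda\ge\frac12\omega^{-18}$, and let $(u,\rho,E)$ be normalized, with content $\Phi$. Let $\tilde u,\tilde\Phi$ be the $(\omega^{12},\Lambda)$-rescalings of $u,\Phi$. Then there is a normalized triple $(u_+,\rho_+,E_+)$ of the other type, whose content is $\equiv\tilde\Phi$, with*
$$\|E_+\|\le\tau/2,\qquad\|u_+-\tilde u\|_{C^2}\le C(Q,\omega,\Lambda).$$

The value $\Lambda=\omega^{-18}$ corresponds to the exponent $1/3$. The factor $\frac12$ is the gain.

*Proof.* The two types differ by an exchange of coordinates, so we treat type $1$. Until the last paragraph of the proof, all constants depend only on $Q$. We impose finitely many smallness conditions on $\omega$ in terms of these constants.

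Put $s=\partial_{22}u$ and $\lambda=\omega^{-2}$, so that $\lambda^{-2}=\tau$. We have $|s|\le K$, and Bernstein's inequality gives
$$\rho,\,s=O_\tau(1),\qquad D^2u=s\,e_2^{\otimes2}+O_\tau(\tau),\qquad E=O_\tau(\tau).$$

**Step 1: adding the profile.** Put $\beta(\rho,s,\gamma)=15\kappa\langle1/b\rangle$, with $b$ from (4.1). This is a smooth, positive, bounded function of the parameters. Define functions of $x$ by
$$\gamma_0=\Big(\frac\rho\Theta\Big)^{1/2},\qquad\gamma=\Big(\frac{\rho-\lambda^{-1}\beta(\rho,s,\gamma_0)}{\Theta}\Big)^{1/2}.$$
For small $\omega$ we have $(2K)^{-1}\le\gamma^2\le\gamma_0^2\le2\rho$. Moreover $\gamma,\gamma_0=O_\tau(1)$ and $\gamma-\gamma_0=O_\tau(\lambda^{-1})$. Therefore
$$\Theta\gamma^2+\lambda^{-1}\beta(\rho,s,\gamma)=\rho+O_\tau(\tau).\tag{5.1}$$

Insert $\rho(x),s(x),\gamma(x)$ into (4.1). Then $g,b,1/b,h$ become functions $Y(x,t)$ that are $2T$-periodic in $t$ and satisfy
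$$|\nabla_x^k\partial_t^lY|\le C_{k,l}\,\tau^k.\tag{5.2}$$
Any $2T$-periodic vector field $Y$ with the bounds (5.2) satisfies
$$Y(x,x_1)\odot e_1\equiv\langle Y\rangle(x)\odot e_1+O_1(\tau).\tag{5.3}$$
To see this, take the symmetric gradient of $W(x,x_1)$, where $W(x,t)=\int_0^t(Y-\langle Y\rangle)$. The field $W$ is periodic in $t$ and again satisfies (5.2).

From now on $g,b,h$ and their $t$-derivatives $g',g'',h',h''$ are evaluated at $(x,x_1)$. Put
$$u_1=u+g,\qquad\phi=x_2+h .$$
Up to errors $O_1(\tau)$, we have
$$\nabla g=g'e_1,\quad \nabla\phi=h'e_1+e_2,\quad D^2\phi=h''e_1^{\otimes2},\quad D^2u_1=g''e_1^{\otimes2}+s\,e_2^{\otimes2}.\tag{5.4}$$
By (2.3),
$$\begin{aligned}\nabla u_1^{\otimes2}+b^2\nabla\phi^{\otimes2}+\frac{15\kappa}{\lambda b}e_1^{\otimes2}\equiv{}&\nabla u^{\otimes2}+\Big(g'^2+b^2h'^2+\frac{15\kappa}{\lambda b}\Big)e_1^{\otimes2}\\&+2b^2h'\,e_2\odot e_1+(b^2-2sg)\,e_2^{\otimes2}+O_1(\tau).\end{aligned}$$
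By (5.3), we may replace the coefficients of $e_1^{\otimes2}$ and $e_2\odot e_1$ on the right by their means. By (4.2) and (5.1), these means are $\rho+O_\tau(\tau)$ and $0$. The coefficient of $e_2^{\otimes2}$ is the constant $c$, so that term is $\equiv0$. Hence
$$\Phi\equiv\nabla u_1^{\otimes2}+b^2\nabla\phi^{\otimes2}+\frac{15\kappa}{\lambda b}e_1^{\otimes2}+O_1(\lambda^{-2}).\tag{5.5}$$

**Step 2: corrugating with the phase $\phi$.** By (2.2) and (5.4), up to errors $O_1(\tau)$,
$$m(e_1,\nabla\phi)=1,\qquad Q(D^2u_1,\nabla\phi^{\otimes2})=sh'^2+g'',\qquad Q(D^2\phi,\nabla\phi^{\otimes2})=h''.$$
Apply Lemma 4 to $u_1,b,\phi$, with $e=e_1$ and frequency $\lambda$, and let $u_2=u_1+w$. By Lemma 7, the function $r$ satisfies
$$|br|\le2\sqrt2\cdot4\kappa+\tfrac12\cdot4\kappa+C\tau\le14\kappa .$$
Consequently $\hat\rho=r+15\kappa/b=O_\lambda(1)$ satisfies $\kappa\le b\hat\rho\le29\kappa$. By (5.5) and (3.1),
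$$\Phi\equiv\nabla u_2^{\otimes2}+\lambda^{-1}\hat\rho\,e_1^{\otimes2}+O_\lambda(\lambda^{-2}).$$
By (3.2), $D^2u_2=O_\lambda(\lambda)$ and $|Q(D^2u_2,e_1^{\otimes2})|\le\sqrt2\,\lambda b+C$.

Now apply the $(\omega^2,\omega^{-3})$-rescaling. It multiplies defects by $\lambda$, divides Hessians by $\lambda$, and turns the frequency $\lambda$ into $\omega$. Let $\Phi_*,v_2$ be the rescalings of $\Phi,u_2$, and let $\rho_2=\hat\rho(\omega^3\,\cdot)$. Then
$$\Phi_*\equiv\nabla v_2^{\otimes2}+\rho_2e_1^{\otimes2}+E_2,\qquad D^2v_2,\ \rho_2=O_\omega(1),\qquad E_2=O_\omega(\omega^2).$$
Using the bounds on $b$ in Lemma 7, we also get
$$\tfrac12\kappa K^{-1/4}\le\rho_2\le29\kappa K^{3/4},\qquad|\rho_2\,Q(D^2v_2,e_1^{\otimes2})|\le29\sqrt2\,\kappa+C\omega^2.\tag{5.6}$$

**Step 3: removing the error.** Put $\vartheta=125\kappa\,\rho_2^{-1/2}=O_\omega(1)$. This function will keep the next defect positive.

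Apply Lemma 5 to $v_2$ and $E_2-\omega^{10}\vartheta\,e_2^{\otimes2}$. We obtain $v_3=v_2+O_1(\omega)$ and $\rho_3=\rho_2+O_1(\omega)$ with
$$\Phi_*\equiv\nabla v_3^{\otimes2}+\rho_3e_1^{\otimes2}+\omega^{10}\vartheta\,e_2^{\otimes2}+O_1(\omega^{20}).\tag{5.7}$$
For small $\omega$ we have $\rho_3\ge\rho_2/2$. Put $a=\sqrt{\rho_3}$, so that $a,\,D^2v_3=O_1(1)$. Since $29\sqrt2<42$, (5.6) gives, for small $\omega$,
$$\tfrac12\sqrt\kappa\,K^{-1/8}\le a\le6\sqrt\kappa\,K^{3/8},\qquad|a^2Q(D^2v_3,e_1^{\otimes2})|\le42\kappa,\qquad124\kappa\le a\vartheta\le126\kappa.\tag{5.8}$$

**Step 4: a straight corrugation.** Put $\mu=2\Lambda\omega^8$. The assumption on $\Lambda$ says that $\mu\ge\omega^{-10}$.

Apply Lemma 4 to $v_3$, with amplitude $a$, phase $x_1$, $e=e_2$ and frequency $\mu$. Let $v_4$ be the perturbed function. The function $r$ of that lemma is now
$$r_4=2\sqrt2\,a\,Q(D^2v_3,e_1^{\otimes2})\sin\mu x_1 ,$$
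and $|ar_4|\le84\sqrt2\,\kappa\le119\kappa$. Put $\rho_4=\vartheta+\omega^{-10}\mu^{-1}r_4=O_\mu(1)$. Then
$$5\kappa\le a\rho_4\le245\kappa.\tag{5.9}$$
From (5.7), (3.1) and (3.2),
$$\Phi_*\equiv\nabla v_4^{\otimes2}+\omega^{10}\rho_4e_2^{\otimes2}+O_\mu(\omega^{20}),\qquad D^2v_4=-\sqrt2\,\mu a\sin(\mu x_1)\,e_1^{\otimes2}+O_\mu(1).$$
By (5.8), (5.9) and $K\ge2000$,
$$\frac2K\le\frac1{40}K^{-3/8}\le\rho_4\le16K^{1/8}\le\frac K2 .$$

Apply the $(\omega^{10},\Lambda\omega^3)$-rescaling. It takes $\Phi_*$ to $\tilde\Phi$, divides Hessians by $\Lambda\omega^8=\mu/2$, and turns the frequency $\mu$ into $2\omega^5$. Let $v$ be the rescaling of $v_4$. Let $\rho_5$ and $s_5$ be the functions $\rho_4$ and $-2\sqrt2\,a\sin\mu x_1$, composed with $x\mapsto x/(\Lambda\omega^3)$. Then $\rho_5,\,s_5=O_{\omega^5}(1)$, and
$$\tilde\Phi\equiv\nabla v^{\otimes2}+\rho_5e_2^{\otimes2}+O_{\omega^5}(\omega^{10}),\qquad D^2v=s_5e_1^{\otimes2}+O_{\omega^5}(\omega^{10}),\tag{5.10}$$
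$$2/K\le\rho_5\le K/2,\qquad|\rho_5s_5|\le2\sqrt2\cdot245\kappa<0.7 .\tag{5.11}$$

**Step 5: restoring the spectral condition.** The function $v$ is bounded. Put $u_+=S_{\tau/4}v$ and $z=v-u_+$. Since $D^2v=O_{\omega^5}(1)$, (2.5) gives, for $l=0,1,2$,
$$\|\nabla^lz\|\le C\tau^{-20}\|\nabla^{20+l}v\|\le C\omega^{-80+5(18+l)}\le C\omega^{10}.\tag{5.12}$$
By (2.3) and (5.10),
$$\tilde\Phi\equiv\nabla u_+^{\otimes2}+\rho_5e_2^{\otimes2}+E_5,\qquad\|E_5\|\le C\omega^{10}.$$
The spectrum of $\tilde\Phi$ lies in $B_{2\tau/\Lambda}\subset B_{\tau/2}$. The spectrum of $\nabla u_+^{\otimes2}$ also lies in $B_{\tau/2}$. Applying $S_\tau$ therefore gives
$$\tilde\Phi\equiv\nabla u_+^{\otimes2}+\rho_+e_2^{\otimes2}+E_+,\qquad\rho_+=S_\tau\rho_5,\quad E_+=S_\tau E_5 .$$

Condition (N1) holds by construction. By (2.5), $\|\rho_+-\rho_5\|\le C\omega^5/\tau=C\omega$. By (5.10) and (5.12),
$$\|D^2u_+-s_5e_1^{\otimes2}\|+\|E_+\|\le C\omega^{10}.$$
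Together with (5.11), these bounds give (N2) and (N3) for type $2$, and $\|E_+\|\le\tau/2$, once $\omega$ is small. None of the smallness conditions involved $\Lambda$ or the given triple.

Finally, $u_++z-\tilde u$ is the sum of the rescalings of four perturbations:
$$u_1-u=O_1(1),\quad u_2-u_1=O_\lambda(\lambda^{-1}),\quad v_3-v_2=O_1(\omega),\quad v_4-v_3=O_\mu(\mu^{-1}).$$
With (5.12), this bounds $\|u_+-\tilde u\|_{C^2}$ in terms of $Q,\omega,\Lambda$. ∎

## 6. Proof of Theorem 3

Fix $\omega$ from Proposition 8. Define $\alpha_0$ by $(\frac12\omega^{-18})^{\alpha_0}=\omega^{-6}$, that is,
$$\alpha_0=\frac{6\log(1/\omega)}{18\log(1/\omega)-\log2}\in\Big(\frac13,\frac12\Big).$$
For $0<\alpha\le\alpha_0$ put $\Lambda=\omega^{-6/\alpha}\ge\frac12\omega^{-18}$. With $\delta_0,\lambda_0$ to be chosen, set
$$\lambda_k=\lambda_0\Lambda^k,\qquad\delta_k=\delta_0\omega^{12k}=\delta_0\Lambda^{-2\alpha k},\qquad F_k=S_{\tau\lambda_k}F .$$
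We construct triples $(u_k,\rho_k,E_k)$ whose $(\delta_k,\lambda_k)$-rescalings are normalized, of alternating types $i_k$, and which satisfy
$$\nabla u_k^{\otimes2}+\rho_ke_{i_k}^{\otimes2}+E_k\equiv F_k.\tag{6.1}$$

**The first triple.** Choose $\nu$ so large that $u_0=S_\nu\underline u$ satisfies $\|u_0-\underline u\|<\varepsilon/2$. Put $i_0=1$, $\rho_0=\delta_0$ and $E_0=F_0-\nabla u_0^{\otimes2}$. Then (6.1) holds, because $\rho_0$ is constant.

The norm $\|E_0\|$ is bounded independently of $\lambda_0$. Fix $\delta_0$ so large that $\|E_0\|\le\tau\delta_0$ for every $\lambda_0$. After rescaling, $\rho_0$ becomes $1$, and the Hessian of $u_0$ is divided by $\delta_0^{1/2}\lambda_0$. So the rescaled triple is normalized for all large $\lambda_0\ge2\nu/\tau$.

By (2.5), for large $\lambda_0$ we also have
$$\|F_{k+1}-F_k\|\le C[F]_{C^{0,2\alpha}}(\tau\lambda_0)^{-2\alpha}\omega^{12k}\le\tfrac12\tau\delta_{k+1}\qquad\text{for all }k.\tag{6.2}$$

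**The inductive step.** Apply Proposition 8 to the $(\delta_k,\lambda_k)$-rescaling of $(u_k,\rho_k,E_k)$. Undo the $(\delta_{k+1},\lambda_{k+1})$-rescaling on the resulting triple, and add $F_{k+1}-F_k$ to its third entry. This defines $(u_{k+1},\rho_{k+1},E_{k+1})$, and (6.1) holds for $k+1$.

The added term has spectrum in $B_{\tau\lambda_{k+1}}$. By (6.2) and the bound $\|E_+\|\le\tau/2$, the new triple is normalized after rescaling.

The proposition also shows that $w_k=u_{k+1}-u_k$ satisfies
$$\|\nabla^lw_k\|\le C\delta_k^{1/2}\lambda_k^{l-1},\qquad l=0,1,2,$$
with $C$ independent of $k$ and $\lambda_0$.

**The limit.** The sequence $u_k$ converges in $C^1(\mathbb R^d)$ to a function $u$. For large $\lambda_0$,
$$\|u-u_0\|\le C\delta_0^{1/2}/\lambda_0<\varepsilon/2 .$$
Splitting the following sum where $\lambda_k|x-y|$ passes $1$ gives two geometric series, so
$$\sum_k|\nabla w_k(x)-\nabla w_k(y)|\le C\delta_0^{1/2}\lambda_0^\alpha\sum_k\lambda_k^{-\alpha}\min\{1,\lambda_k|x-y|\}\le C'|x-y|^\alpha .$$
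Thus $u\in C^{1,\alpha}(\mathbb R^d)$. Finally, $\rho_k\to0$, $E_k\to0$ and $F_k\to F$ uniformly. Passing to the limit in (6.1) gives $\nabla u^{\otimes2}\equiv F$. ∎

## 7. Proofs of Theorems 1 and 2

Let $Q$ be the real or the complex 2-Hessian, and take $\alpha_0$ from Theorem 3. For a scalar function $\psi$ and the $d\times d$ identity matrix $I$,
$$L(\psi I)=Q(D^2\psi,I)=c_Q\,\Delta\psi .$$
Here $c_Q=(n-1)/2$ in the real case and $c_Q=(n-1)/16$ in the complex case.

**Proof of Theorem 2.** Clearly (3) implies (1).

Assume (2). Extend $\psi$ to an element of $C^{0,2\alpha}(\mathbb R^d)$ and put $F=-c_Q^{-1}\psi I$. Then $-LF=f$ in $\Omega$. Every element of $C^0(\overline\Omega)$ extends to a compactly supported continuous function on $\mathbb R^d$. Theorem 3 now gives (3).

We prove that (1) implies (2) for every $\alpha\in(0,\frac12)$. The argument is a form of the quadratic commutator estimate of [CDS]. Let $u\in C^{1,\alpha}(\mathbb R^d)$ solve (1.2) in $\Omega$. Put $u_j=S_{2^j}u$ and $w_j=u_{j+1}-u_j$ for $j\ge0$. By (2.5) and Bernstein's inequality, with constants depending on $u$,
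$$w_j=O_{2^j}(2^{-j(1+\alpha)}),\qquad\text{and hence}\qquad D^2u_j=O_{2^j}(2^{j(1-\alpha)}).$$
Summing (2.3) over $j$ gives
$$\nabla u^{\otimes2}\equiv F:=\nabla u_0^{\otimes2}+\sum_{j\ge0}\big(\nabla w_j^{\otimes2}-2w_jD^2u_j\big).$$
The $j$-th term is $O_{2^j}(2^{-2\alpha j})$. Since $2\alpha<1$, the summation used in §6 shows that $F\in C^{0,2\alpha}(\mathbb R^d)$.

Let $\theta\in C_c^\infty$ equal $1$ near $\overline\Omega$, and let $H$ be the Newtonian potential of $\theta F$. By the Schauder estimates, $H\in C^{2,2\alpha}_{\rm loc}$ [GT, Ch. 4]. Then $\psi=-LH\in C^{0,2\alpha}_{\rm loc}(\mathbb R^d)$, and $\Delta\psi=-LF=f$ in $\Omega$. This is (2). ∎

**Proof of Theorem 1.** Put $p_\alpha=d/(2-2\alpha)$. Then $1\le d/2<p_\alpha<d$ and $p_\alpha\le p$. By the Calderón–Zygmund estimate and the Sobolev–Morrey embedding [GT, Chs. 7 and 9], the Newtonian potential of $f\mathbf 1_\Omega$ lies in
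$$W^{2,p_\alpha}_{\rm loc}(\mathbb R^d)\subset C^{0,2\alpha}_{\rm loc}(\mathbb R^d).$$
Theorem 2 gives the density statement.

For optimality it suffices to consider $1-\frac d{2p}<\alpha'<\frac12$. Choose $x_0\in\Omega$ and $\beta$ with $2-d/p<\beta<2\alpha'$. Then $f=\Delta|x-x_0|^\beta$ belongs to $L^p(\Omega)$. Any $\psi$ with $\Delta\psi=f$ differs from $|x-x_0|^\beta$ by a harmonic function, so it is not $C^{0,2\alpha'}$ near $x_0$. The implication (1)⇒(2) was proved for all exponents below $\frac12$. Hence there is no solution in $C^{1,\alpha'}(\overline\Omega)$. ∎

## References

[CDS] S. Conti, C. De Lellis, L. Székelyhidi Jr., *h-principle and rigidity for $C^{1,\alpha}$ isometric embeddings*, in Nonlinear Partial Differential Equations, Abel Symp. 7, Springer, 2012.

[CHI1] W. Cao, J. Hirsch, D. Inauen, *$C^{1,1/3-}$ very weak solutions to the two dimensional Monge–Ampère equation*, arXiv:2310.06693.

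[CHI2] W. Cao, J. Hirsch, D. Inauen, *A Nash–Kuiper theorem for isometric immersions beyond Borisov's exponent*, 2025.

[CS] W. Cao, L. Székelyhidi Jr., *Very weak solutions to the two-dimensional Monge–Ampère equation*, Sci. China Math. 62 (2019).

[DM] S. Dinew, S. Myga, *Very weak solutions of quadratic Hessian equations*, arXiv:2409.08852.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[IL] D. Inauen, M. Lewicka, *Flexibility for the Monge–Ampère system implies flexibility for isometric immersions into Riemannian manifolds*, arXiv:2611.24712.

[In] D. Inauen, *Flexibility of codimension one $C^{1,\theta}$ isometric immersions*, arXiv:2603.08382.

[Iw] T. Iwaniec, *On the concept of the weak Jacobian and Hessian*, Report Univ. Jyväskylä 83 (2001).

[Ka] A. Källén, *Isometric embedding of a smooth compact manifold with a metric of low regularity*, Ark. Mat. 16 (1978).

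[KN] R. V. Kohn, H.-M. Nguyen, *Analysis of a compressed thin film bonded to a compliant substrate: the energy scaling law*, J. Nonlinear Sci. 23 (2013).

[LP] M. Lewicka, M. R. Pakzad, *Convex integration for the Monge–Ampère equation in two dimensions*, Anal. PDE 10 (2017), 695–727.

[LQ] T. Li, G. Qiu, *Very weak solutions of the Dirichlet problem for 2-Hessian equation*, arXiv:2403.09356.
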